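\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{enumitem}
\usepackage[margin=1.05in]{geometry}
\usepackage[hidelinks]{hyperref}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\KK}{\mathbf K}
\newcommand{\nn}{\mathfrak n}
\newcommand{\fa}{\mathfrak a}
\newcommand{\Lm}{\mathrm L}
\newcommand{\DM}{\mathrm{DM}}
\newcommand{\eff}{\mathrm{eff}}
\newcommand{\tw}{\mathrm{tw}}
\newcommand{\Sm}{\mathrm{Sm}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
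\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=*}

\title[A Whitehead theorem for $\A^1$-connected threefolds]
{A homological Whitehead theorem for $\A^1$-connected threefolds
and a criterion for $\A^1$-contractibility}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider maps between $\A^1$-connected smooth complex varieties of
dimension at most three. We prove that such a map is an $\A^1$-weak
equivalence if and only if it induces an isomorphism on integral
singular homology. Nothing is assumed about the fundamental sheaves.
In particular, a smooth complex threefold is $\A^1$-contractible if
and only if it is $\A^1$-connected and has the homology of a point.
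This answers a question of Liu and Roy in dimension three. The proof
is a Nakayama argument for the motivic group ring of the fundamental
sheaf, with respect to the locally nilpotent ideal generated by Milnor
symbols on curves. A computation of weight complexes passes from
singular homology to motives. Dimensions four and higher are not
treated. An appendix proves the result on quotients of strongly
$\A^1$-invariant groups that the argument requires.
\end{abstract}
\maketitle
\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

This paper compares the $\A^1$-homotopy type of a smooth complex
variety \cite{MV} with the homotopy type of its manifold of complex
points. An $\A^1$-contractible variety is topologically contractible
and $\A^1$-connected. Liu and Roy ask whether a smooth affine variety
can have the last two properties without having the first
\cite[Question~1.0.17(2)]{LR}. For surfaces the answer is no: by the
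work of Choudhury and Roy, the only contractible $\A^1$-connected
surface is the affine plane \cite{CR}, \cite[\S4.4]{ADO}. No such
classification is available in dimension three, where
$\A^1$-contractible varieties have moduli \cite{DF}.

Our main result decides the case of threefolds. It applies to
arbitrary maps, and the varieties need not be affine, proper, or
rational.

\begin{theorem}\label{thm:main}
Let $X$ and $Y$ be $\A^1$-connected smooth complex varieties of
dimension at most three, and let $f:X\to Y$ be a morphism in the
unstable $\A^1$-homotopy category. The following are equivalent.
\begin{enumerate}
\item $f$ is an isomorphism in that category.
\item $f$ induces an isomorphism $M(X)\to M(Y)$ of integral Voevodsky
motives.
\item $f$ induces an isomorphism $H_*(X(\C),\Z)\to H_*(Y(\C),\Z)$.
\end{enumerate}
\end{theorem}

The implications (i)$\Rightarrow$(ii)$\Rightarrow$(iii) are formal.
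The obstacle to (ii)$\Rightarrow$(i) is the fundamental sheaf $G$.
As in Stallings' theorem \cite{Sta}, homology controls its nilpotent
quotients, but this leaves room, for example, for a nontrivial
perfect $G$. We work with the group ring $R$ of $G$ in the category of
homotopy modules with transfers.

Two facts take the place of a nilpotence hypothesis. First, the
symbols $\{a,b\}$ defined over curves generate a locally nilpotent
ideal $\nn$ of Milnor $K$-theory. Modulo $\nn$, the fifth power of the
augmentation ideal of $R$ has no sections over curves in the relevant
degrees. Second, a coefficient system with no sections over curves has
no cohomology on an $\A^1$-connected threefold, however it is twisted
by $G$. Representations modulo $\nn$ therefore lift uniquely from a
nilpotent quotient, and we deduce that $f$ induces an isomorphism of
group rings. The conjugation action of $G$ on its second contraction
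then recovers the groups from the rings.

Whitehead theorems for $S^1$-stable equivalences are due to Wickelgren
and Williams for $\A^1$-simply connected spaces
\cite[Corollary~2.23]{WW}, and to Asok, Bachmann, and Hopkins for
nilpotent ones \cite{ABH}. Both take information about the fundamental
sheaf as an input. Bachmann's conservativity theorems
\cite{Bac18,Bac23}, which we use, relate $S^1$-stable equivalences to
motives. Frolov and Dorofeev compute the fundamental sheaf of the
complement of an embedded line in $\A^3$ \cite{FD}. We use their result
that second contractions of strongly $\A^1$-invariant groups over $\C$
are abelian. They also use the nilpotence of finitely many constant
symbols to terminate a substitution argument.
Proposition~\ref{prop:nil} is the corresponding statement for symbols
varying over curves; it belongs with the nilpotence theorems of
Voevodsky and Kimura \cite{Voe95,Kim}.

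\begin{corollary}\label{cor:contractible}
A smooth complex variety of dimension at most three is
$\A^1$-contractible if and only if it is $\A^1$-connected and has the
integral singular homology of a point.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:main} to $X\to\Spec\C$.
\end{proof}

Liu and Roy proved that vector bundles on a contractible
$\A^1$-connected affine threefold are trivial, and asked whether its
motive is that of a point \cite[Question~1.0.17(1)]{LR}.
Corollary~\ref{cor:contractible} answers this as well. We do not
address their question for threefolds that are only rationally
connected.

The second part proves (iii)$\Rightarrow$(ii). The vanishing theorem
just described shows that $M(X)$ is built from motives of curves. With
rational coefficients, realization is conservative on such motives
\cite{Wil}. With integral coefficients it is not: the cone of a Bott
map $\Z/\ell\to\Z/\ell(1)$ is a nonzero Tate motive without singular
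homology. We show that the weight complex of an $\A^1$-connected
threefold is too short for such a cancellation.

\subsection{Examples}

The $\A^1$-contractibility of exotic threefolds, beginning with the
Koras--Russell threefolds of the first kind, has been established by
arguments adapted to their equations \cite{DF,DPO}. By
Corollary~\ref{cor:contractible} and Lemma~\ref{lem:generic}, it is
enough to compute singular homology and to contract one dense open
subset inside the variety. This gives, for instance, the following
statement, with no hypothesis on the special fibers.

\begin{corollary}\label{cor:fibration}
Let $X$ be a smooth complex threefold with the integral homology of a
point. If there is a morphism $X\to\A^1=\Spec\C[t]$ with generic fiber
$\A^2_{\C(t)}$, then $X$ is $\A^1$-contractible.
\end{corollary}

Theorem~\ref{thm:main} also contains the computation of the
fundamental sheaf in \cite{FD}, because the map to
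$\A^2\setminus\{0\}$ considered there is a homology equivalence of
$\A^1$-connected varieties. Connectedness cannot be dropped from
Corollary~\ref{cor:contractible}, as any contractible surface other
than $\A^2$ shows.

\subsection{Further questions}

The first part uses the dimension mainly through one fact: a point of
codimension at least two on a threefold has transcendence degree at
most one.

\begin{question}
Does the implication \textup{(ii)}$\Rightarrow$\textup{(i)} of
Theorem~\ref{thm:main} hold in every dimension?
\end{question}

For fourfolds our method would need an answer to the next question,
which we do not have.

\begin{question}
Is there an integer $n$ such that every symbol of $n$ units on a
smooth complex surface $S$ has an external power that vanishes in the
Milnor $K$-theory of the function field of $S\times\dots\times S$?
\end{question}

\subsection{Organization of the paper}

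Section~\ref{sec:recall} fixes notation and states the results we
quote. Sections~\ref{sec:symbols}--\ref{sec:lifting} prove the
nilpotence, vanishing, and lifting statements.
Sections~\ref{sec:rings} and~\ref{sec:groups} apply them to group
rings and to fundamental sheaves, which completes the first part. The
second part computes weight complexes and finishes the proofs of
Theorem~\ref{thm:main} and Corollary~\ref{cor:fibration}. The appendix
concerns quotients of strongly $\A^1$-invariant groups.

\part{From motives to homotopy types}

\section{Conventions and recollections}\label{sec:recall}

The ground field is $\C$. Varieties are integral and separated.
Sheaves, torsors, and cohomology are taken in the Nisnevich topology on
$\Sm_\C$, and are extended to essentially smooth schemes by continuity.
A \emph{small field} is a finitely generated extension of $\C$ of
transcendence degree at most one.

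\subsection{Strong groups and torsors}

Write $\Lm$ for motivic localization. For a pointed $\A^1$-connected
space $X$, put $G_X=\pi_1^{\A^1}(X)$ and $\Omega X=\Omega\Lm X$.
A \emph{strong group} is a strongly $\A^1$-invariant sheaf of groups,
and a \emph{strict sheaf} is a strictly $\A^1$-invariant abelian sheaf.
The contraction $G_{-n}(T)$ consists of the sections of $G$ over
$T\times\Gm^n$ that are trivial on each locus $t_i=1$. We use the
following facts. The first four are due to Morel
\cite[Chapters~5--7]{Mor12}.

\begin{enumerate}[label=\textup{(F\arabic*)}]
\item\label{F1} The sheaf $G_X$ is strong, and the higher homotopy
sheaves are strict. Abelian strong groups are strict. If $G$ is strong,
then $BG$ is $\A^1$-local, and $\Hom(G_X,G)$ is the set of classes of
pointed $G$-torsors on $X$.

\item\label{F2} Strong groups are unramified. Thus a generic
trivialization of a torsor on a smooth variety extends, uniquely, if it
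extends at all points of codimension one. Contraction preserves strong
groups and short exact sequences of strong groups.

\item\label{F3} Let $\Delta=\{u=0\}$ be a smooth divisor in a smooth
scheme $V$. Purity gives
$V/(V\setminus\Delta)\simeq S^1\wedge\Gm\wedge\Delta_+$ \cite{MV}.
For strong $G$, a $G$-torsor on $V$ with a trivialization over
$V\setminus\Delta$ is therefore classified by its \emph{residue} in
$G_{-1}(\Delta)$. The residue is natural in $G$ and for maps of pairs
preserving $u$. It equals $1$ exactly when the trivialization extends.

\item\label{F4} Let $T\to B$ be a map of pointed sheaves of spaces,
with $B$ connected and $\A^1$-local. Its fiber is $\A^1$-equivalent to
the fiber of $\Lm T\to B$; see also \cite[Theorem~2.3.3]{AWW}.

\item\label{F5} The quotient of a strong group by a normal strong
subgroup is strong. A homomorphism from a strong group to an
$\A^1$-invariant sheaf of groups has strong image and strong kernel.
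This applies to an action on an $\A^1$-invariant sheaf of sets.
\end{enumerate}

The last fact follows from Proposition~\ref{prop:quotient}, since a
subsheaf of an $\A^1$-invariant sheaf is $\A^1$-invariant. If
$H\subset G$ are strong, then $G/H$ is $\A^1$-invariant, being the
fiber of $BH\to BG$.

Let $\widetilde X\to X$ be the universal $G_X$-torsor. It is
$\A^1$-connected by \ref{F4}. Hence every map from $\widetilde X$ to an
$\A^1$-invariant sheaf of sets is constant. We pass between left and
right actions by inversion.

\begin{lemma}\label{lem:generic}
A smooth variety $X$ is $\A^1$-connected if and only if the inclusion
of some dense open subset $U$ is constant in the $\A^1$-homotopy
category.
\end{lemma}

\begin{proof}
If $X$ is $\A^1$-connected, the generic point is joined to a closed
point by a path in $\Lm X(\C(X))$, and this path is defined over some
$U$. Conversely, if $U\to X$ is constant, then $X$ is a retract of
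$X/U$. This quotient is $\A^1$-connected by \cite[Lemma~6.1.4]{Mor05}.
\end{proof}

\subsection{Motives and homotopy modules}

Let $\DM$ be the stable $\infty$-category of integral motives over
$\C$, with its full subcategory $\DM^{\eff}$. Every sheaf of spaces $T$
has a motive $M(T)$. The functor $M$ is monoidal, preserves colimits,
and inverts $\A^1$-equivalences. We write $\widetilde M$ for reduced
motives and put $E\{1\}=E(1)[1]$.

The heart of the homotopy $t$-structure on $\DM$ is the category of
homotopy modules with transfers \cite{Deg}; we call its objects
\emph{modules} and its homology functors $h_i$. A module $N$ is a
sequence of homotopy invariant sheaves with transfers $N_n$, with
$(N_{n+1})_{-1}=N_n$. One has $N\{m\}_n=N_{n+m}$ and
$\Hom(h_0M(T),N)=N_0(T)$. The tensor product of modules is right exact.
Its unit is unramified Milnor $K$-theory, which we denote by $\KK$.

For pointed $\A^1$-connected $X$, put
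\[
 R_X=h_0M(G_X)=h_0M(\Omega X),\qquad J_X=\ker(R_X\to\KK).
\]
If $S$ is a ring in the category of modules, ring maps $R_X\to S$
correspond to homomorphisms $G_X\to S_0^\times$.

\subsection{Effectivity and conservativity}

We write $\Sigma^\infty$ for suspension $S^1$-spectra. A motivic
$S^1$-spectrum is \emph{$1$-effective} if it lies in the localizing
subcategory generated by the $\Sigma^\infty(\Gm\wedge T_+)$, with $T$
smooth. This subcategory is a tensor ideal. By stratification and
purity it contains $\Sigma^\infty(V/V')$ whenever $V'$ is dense and
open in a smooth scheme $V$.

\begin{theorem}[Bachmann]\label{thm:bachmann}
A bounded below $1$-effective $S^1$-spectrum over $\C$ with zero image
in $\DM$ is zero.
\end{theorem}

\begin{proof}
Its image in $\mathrm{SH}(\C)$ is bounded below and effective. Since
$\C$ has finite $2$-cohomological dimension, that image vanishes by
\cite[Theorem~16]{Bac18}. In characteristic zero, $\Gm$-stabilization
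is conservative on bounded below $1$-effective $S^1$-spectra
\cite[\S4.3; see also Theorem~1.3]{Bac23}.
\end{proof}

Call a strong group \emph{toral} if it has no nontrivial strong
quotient $Q$ with $Q_{-1}=1$.

\begin{lemma}\label{lem:effective}
Let $X$ be a pointed $\A^1$-connected smooth variety. Then
$\Sigma^\infty X$ and $\Sigma^\infty\Omega X$ are $1$-effective, and
$G_X$ is toral.
\end{lemma}

\begin{proof}
Choose $U$ as in Lemma~\ref{lem:generic}. Then $X$ is a retract of
$X/U$, which proves the first assertion.

For $V$ over $X$, let $\widehat V$ be the fiber of $V\to\Lm X$. Take a
cover of $X$ on which the map to $\Lm X$ is constant, with \v Cech
nerve $V_\bullet$. The cofiber of $\widehat U\to\widehat X$ is the
colimit of the spaces $(V_n/(V_n\times_XU))\wedge(\Omega X)_+$, so its
suspension spectrum is $1$-effective. Now $\widehat X$ is
$\A^1$-contractible by \ref{F4}, and
$\widehat U\simeq U\times\Omega X$ has $\Omega X$ as a retract. This
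proves the second assertion.

If $Q_{-1}=1$, a generic trivialization of a $Q$-torsor on $X$ extends
by \ref{F3} and \ref{F2}. Hence every homomorphism $G_X\to Q$ is
trivial.
\end{proof}

\section{Symbols on curves}\label{sec:symbols}

This section constructs the ideal for our Nakayama argument. It must be
locally nilpotent, and it must absorb the sections over small fields of
a high power of $J_X$.

\begin{definition}
A module has \emph{depth at least $m$} if it is a quotient of a direct
sum of modules $h_0M(T)\{m\}$ with $T$ smooth. A module $N$ is
\emph{negligible} if $N_n(\kappa)=0$ for all small fields $\kappa$ and
all $-3\le n\le0$.
\end{definition}

Lower bounds on depth pass to quotients and add under tensor products.
If $E\in\DM^{\eff}$ is bounded below, the lowest nonzero module
$h_n(E\{m\})$ has depth at least $m$. To see this, choose a map
$\bigoplus M(T)[n]\to E$ that is surjective on the lowest homology
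sheaf; its cone is $(n+1)$-connective. In particular, $J_X$ has depth
at least $1$ by Lemma~\ref{lem:effective}.

Let $a,b$ be units on a smooth affine curve $C$. The symbol
$\alpha=\{a,b\}$ defines a morphism $h_0M(C)\{-2\}\to\KK$. Its image is
an ideal $\fa_\alpha$. Let $\nn\subset\KK$ be the sum of all these
ideals.

\begin{proposition}\label{prop:nil}
The ideal $\nn$ is a filtered union of nilpotent ideals.
\end{proposition}

\begin{proof}
A finite sum of nilpotent ideals is nilpotent, and $\fa_\alpha^r$ is
generated by the external power
$\alpha^{\boxtimes r}\in\KK_{2r}(C^r)\subset K^M_{2r}(\C(C^r))$.
We show that some such power is zero.

Regard $\alpha$ as a map $M(C)\to\Z(2)[2]$, and first use rational
coefficients. A point $c\in C$ gives $M(C)=\Q\oplus M_1$ and
$\alpha=\alpha_0+\alpha_1$. The constant symbol
$\alpha_0=\{a(c),b(c)\}$ has square zero. The motive $M_1$ is an
extension of the Jacobian of the completed curve by copies of
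$\Q(1)[1]$. Hence $\Sym^nM_1=0$ for large $n$, by
\cite[Theorem~4.2]{Kim} and the stability of this property under
extensions \cite{Gul}. The symmetric group acts trivially on
$(\Q(2)[2])^{\otimes n}$. Thus $\alpha_1^{\otimes n}$ factors through
$\Sym^nM_1$ and vanishes. Expanding, we find that
$\alpha^{\boxtimes(n+1)}$ is killed by some integer $e>0$.

The group $K_2^M(\C(C))$ is divisible, by the theorems of Tsen and
Merkurjev--Suslin. Write $\alpha=e\beta$ in this group. Then
$\alpha^{\boxtimes(n+2)}=e\,\alpha^{\boxtimes(n+1)}\boxtimes\beta=0$.
\end{proof}

\begin{lemma}\label{lem:depth}
If $N$ has depth at least $5$, then $N/\nn N$ is negligible.
\end{lemma}

\begin{proof}
Let $n\ge-3$ and put $q=n+5\ge2$. By the cancellation theorem,
$(h_0M(T)\{5\})_n(\kappa)$ is a quotient of the group of zero-cycles on
$(T\times\Gm^q)_\kappa$. Therefore $N_n(\kappa)$ is generated by the
elements
\[
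 \tr_{\kappa'/\kappa}\bigl(\{a_1,\dots,a_q\}\,x\bigr),\qquad
 [\kappa':\kappa]<\infty,\quad x\in N_{-5}(\kappa').
\]
If $\kappa$ is small, so is $\kappa'$, and $\{a_1,a_2\}$ is a section
of $\nn$. These elements thus lie in the submodule $\nn N$.
\end{proof}

\section{Cohomology with negligible coefficients}\label{sec:vanishing}

An $R_X$-module $N$ defines a sheaf
$N^{\tw}=\widetilde X\times^{G_X}N_0$ on $X$. On a threefold, a
negligible module can still have sections over divisors. We show that
their classes lift to cohomology with compact supports, where
$\A^1$-connectedness kills them. This is a twisted, nonproper
counterpart of the decomposition of the diagonal \cite{BlS}.

\begin{theorem}\label{thm:vanishing}
Let $X$ be a pointed $\A^1$-connected smooth threefold, and let $N$ be
a negligible $R_X$-module. Then $H^i(X,N^{\tw})=0$ for all $i$.
\end{theorem}

\begin{proof}
\emph{Degrees other than one.}
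A section of $N^{\tw}$ is an equivariant map $\widetilde X\to N_0$. It
is constant, with value in $N_0(\C)=0$.

Local cohomology at a point $x$ of codimension $c$ can be computed on
the henselization, where $\widetilde X$ is trivial. By purity it is
$N_{-c}(\C(x))$, placed in degree $c$. It vanishes for $c\ge2$. By the
coniveau spectral sequence, cohomology with supports in a closed subset
of dimension at most one is zero. It also follows that $H^i=0$ for
$i\ge2$, and that $H^1(X,N^{\tw})$ is generated by the images of the
groups $H^1_Z(X,N^{\tw})$ for prime divisors $i:Z\hookrightarrow X$.
Fix such a divisor. We show that its image is zero.

\emph{The coefficient object.}
We use the six operations for modules over motivic cohomology
\cite{CD}; over $\C$ these modules form $\DM$ \cite{RO}. Let
$p:X\to\Spec\C$ be the structure map and put $\Lambda=M(G_X)$. This
ring acts on $N$ through $R_X$. Regard $\widetilde X$ as a sheaf on
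$\Sm_X$, with motive $M_X(\widetilde X)$ over $X$, and put
\[
 \mathcal N=M_X(\widetilde X)\otimes_{p^*\Lambda}p^*N.
\]
A section of $\widetilde X$ over a smooth $X$-scheme identifies the
restriction of $\mathcal N$ with that of $p^*N$. Hence $\mathcal N$
represents the cohomology of $N^{\tw}$. By the projection formula,
$p_\#\mathcal N=M(\widetilde X)\otimes_\Lambda N$. We write $H^*_c$ for
the cohomology defined by direct image with compact supports.

Choose an affine Nisnevich neighborhood $j:U\to X$ of the generic point
of $Z$ with a section $s:U\to\widetilde X$. Since $\widetilde X$ is
$\A^1$-connected, we may refine $U$ so that $s$ is constant in the
$\A^1$-homotopy category. We may also assume that $S=U\times_XZ$ is
smooth and that $S\to Z$ is an open immersion.

\emph{Lifting to compact supports.}
The counits of the adjunctions give a commutative diagram
\begin{equation}\label{eq:supports}
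\begin{array}{ccccc}
 H^1_c(S,i^!\mathcal N)&\longrightarrow&H^1_c(Z,i^!\mathcal N)
   &\longrightarrow&H^1(Z,i^!\mathcal N)\\
 \big\downarrow&&\big\downarrow&&\big\downarrow\\
 H^1_c(U,\mathcal N)&\longrightarrow&H^1_c(X,\mathcal N)
   &\longrightarrow&H^1(X,\mathcal N).
\end{array}
\end{equation}
The upper right group is $H^1_Z(X,N^{\tw})$. We claim that the upper
composite is bijective. Restriction from $Z$ to $S$ is bijective on
cohomology, because $\dim(Z\setminus S)\le1$. On $S$, purity and the
section $s$ identify $i^!\mathcal N$ with the pullback of
$N\{-1\}[-1]$. It therefore suffices to show that
\[
 H^*_c(S,N\{-1\})\longrightarrow H^*(\overline S,N\{-1\})
 \longrightarrow H^*(S,N\{-1\})
\]
are bijective, where $\overline S$ is a smooth completion with simple
normal crossing boundary $B$. The first map is controlled by
$H^*(B,N\{-1\})$. By closed Mayer--Vietoris and the Gersten complexes
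of the components of $B$, this is computed from the values of $N_{-1}$
and $N_{-2}$ on small fields. The second map is controlled by
$H^*_B(\overline S,N\{-1\})$, which is computed from the values of
$N_{-2}$ and $N_{-3}$ on small fields. All of these are zero, which
proves the claim.

\emph{Vanishing of the lifted classes.}
Since $X$ is a smooth threefold, $p_!\simeq p_\#(-3)[-6]$, and
$j_!=j_\#$. The first lower arrow of \eqref{eq:supports} is therefore
obtained by applying $\Hom(\Z(3)[5],-)$ to
$p_\#j_\#j^*\mathcal N\to p_\#\mathcal N$. This map is the composite
\[
 M(U)\otimes N\xrightarrow{\ M(s)\otimes1\ }M(\widetilde X)\otimes N
 \longrightarrow M(\widetilde X)\otimes_\Lambda N.
\]
It factors through $N$, because $s$ is constant. Finally
$\Hom(\Z(3)[5],N)=H^{-2}(\Spec\C,N_{-3})=0$. The lower composite in
\eqref{eq:supports} is zero, and hence so is the right vertical arrow.
\end{proof}

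\section{Lifting torsors}\label{sec:lifting}

Theorem~\ref{thm:vanishing} will give uniqueness of lifts along a
homomorphism with negligible kernel. Existence is a local question at
the points of codimension at least two. We begin with two lemmas that
hold for arbitrary sheaves of groups.

\begin{lemma}\label{lem:gabber}
Let $V$ be a smooth variety of dimension $d$, let $W\subset V$ be
closed of codimension at least two, and let $T$ be a torsor on
$V\setminus W$. After replacing $V$ by a neighborhood of any given
point of $W$, there are an open $B\subset\A^{d-1}$ and an \'etale map
$e:V\to\A^1_B$ with the following properties.
\begin{enumerate}
\item The map $e$ identifies $W$ with a closed subscheme of $\A^1_B$
that is finite over $B$, and $e^{-1}(W)=W$.
\item The torsor $T$ is the pullback of a torsor $T'$ on
$\A^1_B\setminus W$.
\end{enumerate}
\end{lemma}

\begin{proof}
Nisnevich torsors are generically trivial, so $T$ is trivial outside a
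divisor $Z\supset W$. Gabber's presentation theorem
\cite[Theorem~3.1.1]{CTHK} gives a map $e$ satisfying (i) with $Z$ in
place of $W$. Glue $T$ along $V\setminus Z$ to the trivial torsor on
$\A^1_B\setminus Z$.
\end{proof}

\begin{lemma}\label{lem:local}
Let $1\to D\to G\to Q\to1$ be exact, and let $X$ be an integral
noetherian essentially smooth scheme. Suppose that every $D$-torsor on
every punctured henselization $X^h_x\setminus\{x\}$ is trivial. Then
every $Q$-torsor on $X$ lifts to a $G$-torsor. The hypothesis is
automatic at points of codimension at most one.
\end{lemma}

\begin{proof}
Choose a maximal open $U$ on which a lift exists, and suppose that $x$
is a generic point of $X\setminus U$. The $Q$-torsor is trivial on
$X^h_x$. After trivializing it, lifts over $X^h_x$-schemes are the same
as $D$-torsors. The chosen lift thus gives a trivial $D$-torsor on
$X^h_x\setminus\{x\}$, so it extends over a Nisnevich neighborhood of
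$x$. Gluing along a distinguished square enlarges $U$, a contradiction.
In codimension one the punctured henselization is the spectrum of a
field.
\end{proof}

\begin{proposition}\label{prop:lift}
Let $1\to D\to G\to Q\to1$ be exact, with $D$ strong. Suppose that
$D_{-1}(\kappa)=D_{-2}(\kappa)=1$ for all small fields $\kappa$. Then
every $Q$-torsor on a smooth threefold lifts to a $G$-torsor.
\end{proposition}

\begin{proof}
We first note that $D_{-1}(\kappa(t))=1$ for small $\kappa$. The
residues of an element at the closed points of $\A^1_\kappa$ lie in
values of $D_{-2}$ on small fields. The element therefore belongs to
$D_{-1}(\A^1_\kappa)=D_{-1}(\kappa)=1$.

Consider a $D$-torsor on the punctured henselization at a point of
codimension at least two. It is defined on $V\setminus W$, where $V$ is
a Nisnevich neighborhood and $W$ is the closure of the point. Take $T'$
on $\A^1_B\setminus W$ as in Lemma~\ref{lem:gabber}. Here $B$ is a
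surface, so $W$ does not meet the generic fiber $\A^1_{\C(B)}$. The
torsor $T'$ is trivial on this fiber by strong invariance. The
remaining points of codimension one have residue fields $\kappa(t)$,
with $\kappa$ the function field of a curve in $B$. By \ref{F3} and
\ref{F2}, the trivialization extends to $\A^1_B\setminus W$. Now apply
Lemma~\ref{lem:local}.
\end{proof}

For a pointed $\A^1$-connected smooth threefold $Y$ and an ideal
$\fa\subset\KK$, let $\Gamma_Y(\fa)$ be the image of $G_Y$ in
$(R_Y/\fa R_Y)_0^\times$. Let $\Gamma'_Y$ be the image of $G_Y$ in
$(R_Y/(\nn R_Y+J_Y^5))_0^\times$. These groups are strong by \ref{F5}.
The group $\Gamma'_Y$ is nilpotent, since its elements are congruent to
$1$ modulo a nilpotent ideal.

\begin{proposition}\label{prop:hensel}
For any pointed $\A^1$-connected smooth threefolds $X$ and $Y$, the map
\[
 \Hom(G_X,\Gamma_Y(\nn))\longrightarrow\Hom(G_X,\Gamma'_Y)
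\]
is bijective.
\end{proposition}

\begin{proof}
Let $N$ be the image of $J_Y^5$ in $R_Y/\nn R_Y$. It has depth at least
$5$ and is killed by $\nn$. Hence it is negligible by
Lemma~\ref{lem:depth}. The kernel $D$ of $\Gamma_Y(\nn)\to\Gamma'_Y$ is
strong, and $d\mapsto d-1$ embeds it in $N_0$ as a pointed sheaf. It
follows that $D_{-n}$ embeds in $N_{-n}$. By
Proposition~\ref{prop:lift}, every $\Gamma'_Y$-torsor on $X$ lifts. A
pointing lifts too, since covers of $\Spec\C$ split. This proves
surjectivity.

Suppose that $\varphi$ and $\psi$ have the same image. The formula
$g\cdot x=\varphi(g)\,x\,\psi(g)^{-1}$ makes $N$ an $R_X$-module. It
also defines an action of $G_X$ on the coset $1+N_0$. Twisting this
coset by $\widetilde X$ gives an $N^{\tw}$-torsor on $X$, which has a
section by Theorem~\ref{thm:vanishing}. A section is an equivariant map
$\widetilde X\to1+N_0$. Such a map is constant, and its value is $1$
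because $N_0(\C)=0$. Thus $1$ is fixed by $G_X$, which means that
$\varphi=\psi$.
\end{proof}

\section{Comparison of group rings}\label{sec:rings}

In this section $X$ and $Y$ are pointed $\A^1$-connected smooth
threefolds, and $f:\Lm X\to\Lm Y$ is a pointed map inducing an
isomorphism of motives. Let $F$ be its fiber. We compare the nilpotent
quotients of $G_X$ and $G_Y$, then the group rings, and finally the
loop spaces.

\begin{lemma}\label{lem:stallings}
For every nilpotent strong group $Q$, the map
$\Hom(G_Y,Q)\to\Hom(G_X,Q)$ is bijective.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:effective} and Theorem~\ref{thm:bachmann}, the map
$\Sigma^\infty f$ is an equivalence. Hence $f$ induces an equivalence
on spaces of pointed maps to $K(A,n)$ for every strict sheaf $A$. The
center $A$ of $Q$ and the quotient $Q/A$ are strong by \ref{F5}, and
$BQ$ is the fiber of a map $B(Q/A)\to K(A,2)$. By induction on the
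class of $Q$, the map $f$ induces an equivalence on spaces of pointed
maps to $BQ$.
\end{proof}

\begin{proposition}\label{prop:rings}
The map $R_X\to R_Y$ is surjective, and its kernel is a nilpotent
ideal.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:hensel} and Lemma~\ref{lem:stallings}, the map
$\Hom(G_Y,\Gamma)\to\Hom(G_X,\Gamma)$ is bijective for
$\Gamma=\Gamma_X(\nn)$ and for $\Gamma=\Gamma_Y(\nn)$. Let $q_X,q_Y$ be
the projections to these groups, and let
$\bar f:\Gamma_X(\nn)\to\Gamma_Y(\nn)$ be induced by $f$. The first
bijection gives $t:G_Y\to\Gamma_X(\nn)$ with $tf_*=q_X$. Then
$\bar ftf_*=q_Yf_*$, so the second gives $\bar ft=q_Y$.

The functors $\Hom(G_X,-)$ and $\Hom(G_Y,-)$ commute with filtered
colimits of strong groups, since they classify pointed torsors on
noetherian schemes. By Proposition~\ref{prop:nil}, the map $t$ and both
identities already exist with a nilpotent ideal $\fa$ in place of
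$\nn$. The resulting ring map $R_Y/\fa R_Y\to R_X/\fa R_X$ is inverse
to the one induced by $f$. The kernel of $R_X\to R_Y$ therefore lies in
$\fa R_X$. The cokernel $N$ satisfies $N=\fa N$, so it is zero.
\end{proof}

\begin{proposition}\label{prop:fiber}
The map $M(F)\to\Z$ is an isomorphism.
\end{proposition}

\begin{proof}
Its cone $E$ is a module over the ring $A_Y=M(\Omega Y)$, and is
effective and connective. The homotopy orbits of $\Omega Y$ on $F$ and
on the point are $\Lm X$ and $\Lm Y$. Hence
$\Z\otimes_{A_Y}E=\cone M(f)=0$.

Suppose that $E\ne0$, and let $N=h_n(E)$ be its lowest nonzero module.
It is an $R_Y$-module of depth at least $0$, and
$N/J_YN=h_n(\Z\otimes_{A_Y}E)=0$. Thus $N=J_Y^5N$ has depth at least
$5$, and $N/\nn N$ is negligible.

Let $N'$ be any $R_Y$-module. For a smooth scheme $T$ with a map to
$\Lm Y$ whose fiber is $\widehat T$, we have
\[
 \RHom_{A_Y}(M(\widehat T),N')\simeq R\Gamma(T,(N')^{\tw}).
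\]
Indeed, the left side satisfies Nisnevich descent in $T$, and a local
trivialization $\widehat T\simeq\Omega Y\times T$ identifies it with
$R\Gamma(T,N'_0)$. Taking $T=Y$ and $T=X$ and using \ref{F4}, we obtain
a fiber sequence
\[
 \RHom_{A_Y}(E,N')\longrightarrow R\Gamma(Y,(N')^{\tw})
 \longrightarrow R\Gamma(X,(N')^{\tw}).
\]
The $n$th cohomology group of its first term is $\Hom_{R_Y}(N,N')$.
This functor of $N'$ therefore commutes with filtered colimits. By
Theorem~\ref{thm:vanishing} it vanishes on negligible modules, in
particular on $N/\nn N$. It follows that the projection $N\to N/\fa N$
is zero for some nilpotent ideal $\fa$. Then $N=\fa N=0$, a
contradiction.
\end{proof}

\begin{corollary}\label{cor:loops}
The map $\Sigma^\infty\Omega X\to\Sigma^\infty\Omega Y$ is an
equivalence, and $\Sigma^\infty F=0$.
\end{corollary}

\begin{proof}
Put $A_X=M(\Omega X)$. Since $\Lm X$ is connected, $F$ is the space of
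homotopy orbits of $\Omega X$ on $\Omega Y$. The map
$(g,h)\mapsto([g],gh)$ identifies $A_Y\otimes_{A_X}A_Y$ with
$M(F)\otimes A_Y$, and identifies multiplication with the projection to
$A_Y$. By Proposition~\ref{prop:fiber}, multiplication is an
equivalence. Hence the cone $E$ of $A_X\to A_Y$ satisfies
$A_Y\otimes_{A_X}E=0$. A lowest nonzero module $N$ of $E$ would satisfy
$R_Y\otimes_{R_X}N=0$, which Proposition~\ref{prop:rings} excludes.
Thus $M(\Omega f)$ is an isomorphism.

Lemma~\ref{lem:effective} and Theorem~\ref{thm:bachmann} now give the
first assertion. The second follows on taking homotopy orbits under
$\Omega X$.
\end{proof}

\section{Recovering the fundamental sheaf}\label{sec:groups}

It remains to pass from group rings to groups. For this we need an
action of a toral group on a strict sheaf that is close to faithful.
Conjugation on the second contraction provides one.

\begin{lemma}[{\cite[Proposition~3.3]{FD}}]\label{lem:abelian}
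For every strong group $G$, the sheaf $G_{-2}$ is abelian, and hence
strict.
\end{lemma}

\begin{proof}
We recall the argument. One has
$G_{-n}(T)=[S^1\wedge\Gm^{\wedge n}\wedge T_+,BG]_*$. The commutator of
$a,b\in G_{-2}(T)$ is the pullback of $[a(x),b(y)]\in G_{-4}(T)$ along
the diagonal $\Gm^{\wedge2}\to\Gm^{\wedge4}$. Now
$\pi_1^{\A^1}(S^1\wedge\Gm^{\wedge2})=\KK_2^{\mathrm{MW}}$, where
$[t][t]=[t][-1]$. After one suspension, the diagonal is thus homotopic,
up to a permutation, to $(s,t)\mapsto(s,t,-1,-1)$. This map is null,
since $[-1][-1]=0$ in $K_2^{\mathrm{MW}}(\C)$.
\end{proof}

Let $V_n(G)\subset G$ be the image of the evaluation map
$G_{-n}\times\Gm^n\to G$. It is a subsheaf of sets, stable under
conjugation. A subgroup $H$ contains $V_n(G)$ exactly when
$H_{-n}=G_{-n}$. By \ref{F2} and \ref{F5}, a normal strong subgroup of
a toral group $G$ that contains $V_1(G)$ is equal to $G$. For any
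subsheaf $V\subset G$ stable under conjugation, the centralizer $C(V)$
is the kernel of the action on $V$. It is normal, and it is strong by
\ref{F5}.

\begin{lemma}\label{lem:kernel}
Let $G$ be toral.
\begin{enumerate}
\item If $G_{-2}=1$, then $G$ is abelian.
\item The kernel of the conjugation action of $G$ on $G_{-2}$ is
nilpotent of class at most two.
\end{enumerate}
\end{lemma}

\begin{proof}
For sections $a,b$ of $G_{-1}$, the commutator $[a(x),b(y)]$ is a
section of $G_{-2}$. In case (i), the group $C(V_1(G))$ therefore
contains $V_1(G)$, so it is $G$. The center then contains $V_1(G)$, so
it too is $G$.

The kernel in (ii) is $K=C(V_2(G))$. Its centralizer $C(K)$ contains
$V_2(G)$. The toral group $G/C(K)$ thus has trivial second contraction,
and it is abelian by (i). Hence $[K,K]\subset C(K)$.
\end{proof}

Write $\Z_{\A^1}[T]$ for the free strict sheaf on a sheaf of sets $T$.
A subgroup $H\subset G$ is \emph{dense} if
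$\Z_{\A^1}[H]\to\Z_{\A^1}[G]$ is surjective. Density passes to images
under surjections. The tensor product of strict sheaves is right exact.
So if $H$ is dense and $T$ is any sheaf, a map from $G\times T$ to a
strict sheaf is zero as soon as it is zero on $H\times T$.

\begin{proposition}\label{prop:dense}
A dense toral subgroup $H$ of a toral group $G$ is equal to $G$.
\end{proposition}

\begin{proof}
The conjugation map $G\times H_{-2}\to G_{-2}/H_{-2}$ is zero by
density. Hence $V_2(H)$ is stable under conjugation by $G$. It thus
lies in the kernel $H_0\subset H$ of the action of $G$ on $G/H$. This
kernel is normal and strong. Dividing both groups by $H_0$, we may
assume that $H_{-2}=1$. Then $H$ is abelian by Lemma~\ref{lem:kernel}.

Two further applications of density show that the map
\[
 G\times G\times G_{-2}\longrightarrow G_{-2},\qquad
 (g,g',x)\longmapsto gg'\cdot x-g'g\cdot x,
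\]
is zero. Thus $G/K$ is abelian, where $K$ is the kernel in
Lemma~\ref{lem:kernel}(ii). Consequently
$1\subset Z(K)\subset K\subset G$ is a series of normal strong
subgroups with abelian quotients.

We show by induction on the length of such a series that a dense strong
subgroup is the whole group. Let $A$ be the first nontrivial term. The
induction hypothesis for $G/A$ gives $AH=G$. Then
$G/H\cong A/(A\cap H)$ is an $\A^1$-invariant quotient of $A$, hence a
strict sheaf. The projection $G\to G/H$ is zero on $H$, so it is zero.
\end{proof}

\begin{theorem}\label{thm:motive}
In Theorem~\ref{thm:main}, condition \textup{(ii)} implies
\textup{(i)}.
\end{theorem}

\begin{proof}
Multiplying by affine spaces, we may assume that $X$ and $Y$ are
threefolds. Since $\Lm Y$ is connected, we may represent $f$ by a
pointed map $\Lm X\to\Lm Y$, with fiber $F$. On zeroth homotopy
sheaves, Corollary~\ref{cor:loops} gives
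$\Z_{\A^1}[G_X]\cong\Z_{\A^1}[G_Y]$.

The image of $G_X$ in $G_Y$ is therefore dense. Both it and $G_Y$ are
toral by Lemma~\ref{lem:effective}. By Proposition~\ref{prop:dense},
the map $G_X\to G_Y$ is surjective, so $F$ is connected.

The action of $G_X$ on the strict sheaf $(G_X)_{-2}$ factors through
$\Z_{\A^1}[G_X]$. Hence the kernel of $G_X\to G_Y$ acts trivially, and
it is nilpotent by Lemma~\ref{lem:kernel}. The strong group $\pi_1(F)$
is a central extension of this kernel, so it is nilpotent as well.

Suppose that $F$ is not contractible, and let $\pi_n(F)$ be its lowest
nontrivial homotopy sheaf. It has a nonzero strict quotient $A$; for
$n=1$ one obtains it by dividing repeatedly by the center. This gives
an essential map $F\to K(A,n)$, contradicting $\Sigma^\infty F=0$.
Hence $f$ is an equivalence.
\end{proof}

\part{From singular homology to motives}

\section{Weight complexes of \texorpdfstring{$\A^1$}{A1}-connected
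threefolds}\label{sec:weights}

We describe the motive of an $\A^1$-connected threefold by complexes of
lattices and abelian varieties, and bound their lengths. Throughout
this part, $H_*$ denotes the integral homology of the Betti
realization.

Let $\mathcal A\subset\DM$ consist of the direct summands of finite
sums of motives $M(C)(j)[2j]$, where $C$ is a smooth projective curve
and $j\in\Z$. Let $\mathcal D$ be the thick subcategory it generates.

\begin{lemma}\label{lem:curves}
The motive of an $\A^1$-connected smooth threefold $X$ belongs to
$\mathcal D$.
\end{lemma}

\begin{proof}
The motive $M(X)$ is compact. By Neeman's theorem
\cite[Theorem~2.1]{Nee}, it suffices to prove that $\RHom(M(X),E)=0$
whenever $E$ is right orthogonal to $\mathcal D$. By the Gysin
triangle, $\mathcal D$ contains all twists of motives of smooth curves
and points. Hence every $h_i(E)$ vanishes on small fields.
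Theorem~\ref{thm:vanishing}, with the trivial action, gives
$H^*(X,h_i(E)_0)=0$. The hypercohomology spectral sequence converges
because $X$ has finite cohomological dimension, and the claim follows.
\end{proof}

We recall Bondarko's theory \cite{Bon09},
\cite[\S\S2.3, 4.3, 5.2, 6]{Bon10}. There is an exact \emph{weight
complex} functor from geometric motives to the homotopy category of
bounded complexes of Chow motives. Every $E\in\mathcal D$ has a finite
descending filtration with layers $P^i[-i]$, where $P^i\in\mathcal A$.
The connecting maps make $P^\bullet$ a weight complex of $E$. If $X$ is
a smooth threefold with a simple normal crossing completion
$\overline X$, another weight complex of $M(X)$ is
\begin{equation}\label{eq:gysin}
 M(\overline X)\to M(B^{(1)})(1)[2]\to M(B^{(2)})(2)[4]
 \to M(B^{(3)})(3)[6],
\end{equation}
in degrees $0,\dots,3$. Here $B^{(i)}$ is the disjoint union of the
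$i$-fold intersections of boundary components.

Put $T_w(E)=H_w(P^\bullet)$. This is a complex of integral Hodge
structures, well defined up to homotopy. There is a spectral sequence
\begin{equation}\label{eq:ss}
 E_2^{i,w}=H^i(T_w(E))\Longrightarrow H_{w-i}(E),\qquad
 d_r:E_r^{i,w}\to E_r^{i+r,w+r-1},
\end{equation}
which is functorial in $E$. It degenerates after tensoring with $\Q$:
by the Hodge realization \cite{Hub}, its differentials are then maps
between pure Hodge structures of different weights.

To recover $E$ from these complexes we use slices. Let $E_j$ be the
image of $E\{-j\}$ under the right adjoint $\DM\to\DM^{\eff}$. Its
homology sheaves are $h_i(E)_{-j}$. Put
\begin{equation}\label{eq:slice}
 \nu_j(E)=\cone\bigl(E_{j+1}\{1\}\to E_j\bigr)[-j],
\end{equation}
so that $\nu_j(E)(j)[2j]$ is the $j$th slice of $E$. Let $\mathcal G$
be the category of commutative group schemes that are extensions of a
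lattice by an abelian variety.

\begin{lemma}\label{lem:slices}
\leavevmode
\begin{enumerate}
\item For $P\in\mathcal A$, the object $\nu_j(P)$ is a sheaf belonging
to $\mathcal G$. Up to Tate twist, and naturally in $P$,
\[
 H_{2j}(P)=\pi_0(\nu_jP),\qquad H_{2j+1}(P)=H_1((\nu_jP)^\circ).
\]
\item For $E\in\mathcal D$, the cohomology sheaves of $\nu_j(E)$ are
those of the complex $\nu_j(P^\bullet)$. If $\nu_j(E)=0$ for all $j$,
then $E=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
One has $M(C)=\Z\oplus\Jac(C)\oplus\Z(1)[2]$
\cite[Theorem~3.4.2]{Voe00}. It suffices to check (i) on the objects
$A(l)[2l]$, with $A=\Z$ or $A=\Jac(C)$, and on maps between them. These
sheaves $A$ have zero contraction. Hence $\nu_j(A(l)[2l])$ is $A$ for
$j=l$ and zero otherwise. A map between two such objects with the same
$l$ is a homomorphism of group schemes. If the twists differ, the map
is zero on every $\nu_j$, and it is zero on homology for reasons of
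degree.

For (ii), apply the exact functor $\nu_j$ to the filtration of $E$. The
slice tower of $E$ is finite, because this holds for the generators
above.
\end{proof}

The upper bounds in the next proof are obtained as in Chow-weight
homology \cite{BoS}.

\begin{proposition}\label{prop:range}
Let $X$ be a pointed $\A^1$-connected smooth threefold. The complex
$T_w(\widetilde M(X))$ is contractible unless $2\le w\le6$. In that
range it is homotopy equivalent to a complex of torsion-free Hodge
structures concentrated in the following degrees:
\[
\begin{array}{c|ccccc}
 w&2&3&4&5&6\\ \hline
 \text{degrees}&0&0&0,1&1&0,1,2
\end{array}
\]
\end{proposition}

\begin{proof}
Put $E=\widetilde M(X)$, and choose $P^\bullet$ in $\mathcal A$ by
Lemma~\ref{lem:curves}. The terms of $H_w(P^\bullet)$ are torsion-free.
If a bounded complex in an idempotent complete additive category is
homotopy equivalent to one in degrees at most $b$, its terms above $b$
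can be split off in contractible summands. The same is true of lower
bounds. We may therefore prove each bound separately.

The complex \eqref{eq:gysin} shows that only degrees $i\ge0$ and values
$0\le w\le6$ are needed. Abelian varieties are $\A^1$-invariant, so the
Albanese map of $\overline X$ is constant. Hence
$H_5(\overline X)=H^1(\overline X)=0$, and only degrees $i\ge1$ are
needed for $w=5$.

It remains to obtain the bound $i\le j-1$ for $w=2j$ and $w=2j+1$.
Since $X$ is $\A^1$-connected, $h_i(E)=0$ for $i\le0$. By
\eqref{eq:slice} and Lemma~\ref{lem:slices}, the complex of sheaves
$\nu_j(P^\bullet)$ is exact in degrees at least $j$. If its top degree
$n$ is at least $j$, its last differential is surjective.

We claim that this surjection splits in $\mathcal G$. Its target is a
summand of a sum of Albanese schemes $\Z\oplus\Jac(C)$. For
$A\in\mathcal G$,
\[
 \Hom_{\mathcal G}(\Z\oplus\Jac(C),A)=A(C)=A(\C(C)),
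\]
and a surjection of Nisnevich sheaves is surjective on fields. This
proves the claim. We may thus cancel top terms until
$\nu_j(P^\bullet)$ lies in degrees at most $j-1$.
Lemma~\ref{lem:slices}(i) transfers this bound to $T_{2j}$ and
$T_{2j+1}$.
\end{proof}

\section{Homology equivalences and contractibility}\label{sec:homology}

The bounds of Proposition~\ref{prop:range} leave no room for
differentials in \eqref{eq:ss}. They also confine torsion to the
smallest step of the filtration on each homology group. An integral
homology equivalence is then forced to be a filtered isomorphism.

\begin{theorem}\label{thm:betti}
In Theorem~\ref{thm:main}, condition \textup{(iii)} implies
\textup{(ii)}.
\end{theorem}

\begin{proof}
As before, assume that $f$ is a pointed map of threefolds. Let
$E\in\mathcal D$ be the cone of $\widetilde M(f)$, so that $H_*(E)=0$.

For $\widetilde M(X)$ and $\widetilde M(Y)$, the pairs $(i,w)$ that can
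contribute to $H_n$ in \eqref{eq:ss} are as follows:
\[
\begin{array}{c|c|c|c|c|c}
 n&2&3&4&5&6\\ \hline
 (i,w)&(0,2)&(0,3),\ (1,4)&(0,4),\ (1,5),\ (2,6)&(1,6)&(0,6)
\end{array}
\]
A nonzero differential would have target $(2,6)$ and source $(0,5)$,
which does not occur. Both spectral sequences therefore degenerate
integrally. The terms $(0,3)$, $(0,4)$, and $(1,5)$ are torsion-free,
since each is the lowest cohomology group of a complex of torsion-free
groups. Hence each step of the filtration on $H_n$ is either zero for
reasons of degree, or the inverse image of the corresponding step on
$H_n\otimes\Q$.

The rational spectral sequence of $E$ degenerates and converges to
zero. Thus $f$ is an isomorphism on rational $E_2$-terms, and so a
filtered isomorphism on rational homology. By the preceding paragraph,
the bijection induced by $f$ on integral homology is a filtered
isomorphism too. It follows that every $T_w(f)$ is a
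quasi-isomorphism.

For even $w=2j$, this says that the complex of lattices
$\pi_0(\nu_jP^\bullet)$ attached to $E$ is exact. For odd $w=2j+1$, the
source and target of $T_w(f)$ are concentrated in the same single
degree. So $T_w(f)$ is an isomorphism of Hodge structures, and $T_w(E)$
is contractible as a complex of Hodge structures. The functor $H_1$ from
abelian varieties to integral Hodge structures is fully faithful. Hence
the complex $(\nu_jP^\bullet)^\circ$ is contractible. The complex of
sheaves $\nu_j(P^\bullet)$ is therefore exact for every $j$, and $E=0$
by Lemma~\ref{lem:slices}.
\end{proof}

Theorems~\ref{thm:motive} and~\ref{thm:betti} together prove
Theorem~\ref{thm:main}.

\begin{proof}[Proof of Corollary~\ref{cor:fibration}]
Let $\pi:X\to\A^1$ be the given morphism. Choose a finite set $\Sigma$
such that $\pi^{-1}(B)\cong B\times\A^2$ over
$B=\A^1\setminus\Sigma$. By the Kummer sequence, $\mathcal O(X)^\times$
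and $\Pic(X)$ are divisible. In particular, no $t-c$ is a unit, so all
fibers are nonempty. Let $m_c\in\Z^{r_c}$ be the vector of
multiplicities of the fiber over $c$. Then
\[
 \Pic(X)=\bigoplus_{c\in\Sigma}\Z^{r_c}/\Z m_c.
\]
This group is finitely generated and divisible, hence zero. Each fiber
is therefore irreducible of multiplicity one, and contains a point
where $\pi$ is smooth.

For $c\in\Sigma$, the points of $\A^2(\C((t-c)))$ that extend to
sections of $\pi$ over $\C[[t-c]]$ form an open set. It is nonempty by
Hensel's lemma. The ring $\mathcal O(B)$ is dense in
$\prod_{c\in\Sigma}\C((t-c))$, so $\pi$ has a section $\sigma$ over all
of $\A^1$. A linear homotopy in $B\times\A^2$ joins the inclusion of
this open set to $\sigma\pi$, which factors through $\A^1$. By
Lemma~\ref{lem:generic}, $X$ is $\A^1$-connected. Now apply
Corollary~\ref{cor:contractible}.
\end{proof}

\appendix
\section{Quotients of strong groups}\label{app:quotients}

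The following statement is due to Choudhury and Hogadi \cite{CH}. A gap
in their argument is recorded in the introduction of \cite{ABH}, and a
proof appears in a recent preprint of Du \cite[Theorem~4.5]{Du}. We
include a proof for completeness. It uses only \ref{F1}--\ref{F3},
Lemmas~\ref{lem:gabber} and~\ref{lem:local}, and one lemma of
\cite{ABH}.

\begin{proposition}\label{prop:quotient}
Let $1\to D\to G\to Q\to1$ be exact, with $G$ strong. If $D$ is strong
or $Q$ is $\A^1$-invariant, then both $D$ and $Q$ are strong.
\end{proposition}

\begin{proof}
The two hypotheses are equivalent by \cite[Lemma~2.7]{ABH}. Assume
both. It remains to prove that $Q$-torsors on $\A^1_U$ are trivial for
every henselian local essentially smooth $U$. Indeed, $BQ$ then agrees
on stalks with the sheaf of maps from $\A^1$ to $BQ$.

\emph{Generic injectivity.}
Suppose that $g\in G(U)$ belongs to $D$ at the generic point. Its
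residues in $D_{-1}\subset G_{-1}$ are trivial, so $g\in D(U)$. Thus a
section of $Q$ is determined by its generic value. The same holds for
the $\A^1$-invariant sheaf $Q'=G_{-1}/D_{-1}$.

\emph{Extension in codimension two.}
Let $q\in Q(V\setminus W)$, with $W$ of codimension at least two in a
smooth variety $V$. We claim that $q$ extends to $V$. Let $T$ be the
$D$-torsor of lifts of $q$. Since $G$ is unramified, it suffices to
trivialize $T$ after replacing $V$ by a Nisnevich neighborhood of a
given point of $W$.

Take $T'$ on $\A^1_B\setminus W$ as in Lemma~\ref{lem:gabber}. The
induced $G$-torsor becomes trivial on $V\setminus W$, so it extends to
$\A^1_B$ by gluing. It is therefore trivial after replacing $B$ by a
Nisnevich neighborhood. Then $T'$ is the torsor of lifts of some
$q'\in Q(\A^1_B\setminus W)$. Shrinking $B$, choose a section of
$\A^1_B$ missing $W$. On the generic fiber, $q'$ equals its value along
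this section, by $\A^1$-invariance. By generic injectivity, $q'$ is
pulled back from $B$. It thus lifts to $G$ locally on $B$, which proves
the claim. Consequently a generic trivialization of a $Q$-torsor
extends if it extends in codimension one.

\emph{Residues for $Q$.}
Let $O$ be an essentially smooth henselian discrete valuation ring,
with parameter $u$, fraction field $K$, and coefficient field $\kappa$.
For $r\in G_{-1}(\kappa)$, the element $r(u)\in G(K)$ has residue $r$.
By \ref{F3}, every element of $G(K)$ has the form $g\,r(u)$, with
$g\in G(O)$ and $r$ its residue; compare \cite[Proposition~4.2]{FD}.
The same holds for $D$. Hence the coset $G(O)D(K)\,r(u)$ consists of
the elements with residue in $D_{-1}(\kappa)r$. A $Q$-torsor on $O$
with a generic trivialization determines such a coset. It therefore has
a residue in $Q'(\kappa)$, computed from any lift to $G$. This residue
is $1$ exactly when the trivialization extends.

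\emph{Torsors on the affine line.}
Let $T$ be a $Q$-torsor on $\A^1_U$. On the generic fiber it lifts to
$G$ by Lemma~\ref{lem:local}, so it has a trivialization $\tau$ there.
Normalize $\tau$ so that its restriction to the zero section extends
over $U$. We must extend $\tau$ across the vertical divisors. For this
we may assume that $U=\Spec O$ with $O$ as above. Put
$\Delta=\A^1_\kappa$, and let $\rho\in Q'(\kappa(t))$ be the residue of
$(T,\tau)$ along $\Delta$.

Let $V$ be the henselization of $\A^1_O$ at a closed point of $\Delta$.
We claim that every $D$-torsor on $V\setminus\Delta$ is trivial. Such a
torsor is trivial outside a curve $Z\subset V$ with no component in
$\Delta$. This curve is finite over the henselian ring $O$. By
Nakayama's lemma it is a closed subscheme of $\A^1_O$, and its inverse
image in $V$ is $Z$. Gluing with the trivial torsor on
$\A^1_K\setminus Z$ shows that our torsor is pulled back from $\A^1_K$.
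The claim follows.

The torsor $T$ is trivial on $V$. By the claim, $(T,\tau)|_V$ lifts to
a $G$-torsor with a trivialization outside $\Delta$. By \ref{F3},
$\rho$ is regular at the chosen point. Hence
$\rho\in Q'(\A^1_\kappa)=Q'(\kappa)$. By naturality, its value at $0$
is the residue of the restriction of $(T,\tau)$ to the zero section,
which is $1$. Thus $\rho=1$, and $\tau$ extends.
\end{proof}

\end{document}
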